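\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\BP}{\mathbb P}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\newcommand{\nm}[1]{\|#1\|}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[The error term in algebraic hyperbolicity]
{On the Error Term in Algebraic Hyperbolicity of Log Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lang--Vojta conjecture bounds the log canonical degree of a curve $C$
by its Euler characteristic, up to an error $\eps\deg C$ and outside a
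closed set $Z_\eps$. We show that the error admits no power saving and that
$Z_\eps$ admits no polynomial bound. One fixed rational surface carries
infinitely many rational curves with $K\cdot C>\deg C/(\log\deg C)^2$, and
on it $Z_\eps$ has at least $\exp(\eps^{-1/2+o(1)})$ components. The same
lower bound holds in Vojta's conjecture over a number field, and in the
truncated form of the conjecture for the complement of any five or more
lines in general position in $\BP^2$.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\subsection{Lang--Vojta Conjecture}

Let $X$ be a smooth projective variety, $D$ a divisor with simple normal
crossings and $H$ an ample divisor. For a curve $C\not\subset D$ with
normalization $\nu:C^\nu\to X$, write
\[
\deg C=H\cdot C,\qquad \chi(C,D)=2g(C^\nu)-2+\#\nu^{-1}(D),\qquad
\chi^+=\max(\chi,0).
\]
X. Chen \cite{C} called $(X,D)$ algebraically hyperbolic when $\chi(C,D)$
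is at least a fixed positive multiple of $\deg C$. He proved that
\begin{equation}\label{chen}
\chi(C,D)\ge (d-2n)\deg C
\end{equation}
if $D\subset\BP^n$ is a very general hypersurface of degree $d$, or a very
general union of $d$ hyperplanes. Lines show that $d-2n$ cannot be
improved. For most curves the coefficient should nevertheless be $d-n-1$,
the degree of $K_{\BP^n}+D$. This is an instance of the following
conjecture \cite{V1,V2}.

\begin{conj}[Lang--Vojta Conjecture]\label{LV}
For each $\eps>0$ there are a constant $A$ and a proper closed subset
$Z_\eps\subset X$ containing $D$ such that
\begin{equation}\label{lv}
(K_X+D)\cdot C\le A\,\chi^+(C,D)+\eps\deg C
\end{equation}
for all curves $C\not\subset Z_\eps$.
\end{conj}

The truncated form of Vojta's conjecture predicts in addition that $A=1$ is
allowed for rational curves. In unbounded genus a larger constant is needed
\cite{ACG}.

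The qualitative side of the subject has changed very recently. Guo, Hou and
Xie proved the Kobayashi conjecture for almost all hypersurfaces of large
dimension \cite{GHX1}, and the Green--Griffiths--Lang conjecture for
surfaces \cite{GHX2}. The analytic counterpart of \eqref{lv} for surfaces is
proved in \cite{SMT}. OpenAI has announced a proof of Vojta's conjecture,
together with a geometric inequality for curves \cite{O}. We know this last
work only through the references to it in \cite{GHX2,LZZ}, and we do not
use it.

We are concerned here with the quantitative side.

\begin{question}\label{Q}
Can the number and the degrees of the components of $Z_\eps$ be bounded by
a power of $1/\eps$? On a surface, can $\eps\deg C$ be replaced by
$O((\deg C)^{\theta})$ for some $\theta<1$?
\end{question}

The classical cases suggest a positive answer. For fixed linear forms and
places, the number of subspaces needed to contain the large solutions in
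the subspace theorem is polynomial in $1/\eps$ \cite{EF}. For curves over
function fields, Vojta's inequality holds with a square root error
\cite{LZZ}. Finally, let $D\subset\BP^2$ be a triangle and $p\notin D$.
Corvaja and Zannier \cite{CZ} proved that
\[
\mult_pC\le 4\big((\deg C)^2\chi(C,D)\big)^{1/3}
\]
unless $C$ is a translate of a subtorus. This gives \eqref{lv} on the
blowup at $p$, with $A=O(\eps^{-2})$ and with $O(\eps^{-2})$ exceptional
curves, all of degree $O(1/\eps)$.

We show that both answers are negative, by an exponential margin.

\begin{defn}\label{def}
Let $\delta$ be a real function defined on all but finitely many curves of
a polarized surface. We say that $\delta$ has {\it exponentially many
exceptions\/} if there is $c>0$ such that, for every small $\eps>0$, there
are at least
\[
\exp\Big(\frac{c}{\sqrt{\eps\log(1/\eps)}}\Big)
\]
rational curves $C$ satisfying both
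\[
\delta(C)>\eps\deg C\qquad\text{and}\qquad
\deg C\ge\exp\Big(c\sqrt{\frac{\log(1/\eps)}{\eps}}\Big).
\]
\end{defn}

The last inequality gives $(\log\deg C)^2\ge1/\eps$ for small $\eps$. So for
such a $\delta$ there are infinitely many rational curves with
\begin{equation}\label{log}
\delta(C)>\frac{\deg C}{(\log\deg C)^2}.
\end{equation}

Our main theorem concerns a surface without boundary. Rational curves then
have $\chi^+=0$, so the result applies whatever $A$ is, and however it
depends on $\eps$.

\begin{thm}\label{main}
There is a smooth projective rational surface $S$ on which the function
$C\mapsto K_S\cdot C$ has exponentially many exceptions, for every
polarization. In particular $S$ contains infinitely many rational curves
with
\[
K_S\cdot C>\frac{\deg C}{(\log\deg C)^2}.
\]
The surface, and parametrizations of all the curves constructed, are
defined over one number field $F$.
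\end{thm}

The last sentence carries the lower bound over to arithmetic.

\begin{cor}\label{arith}
Let $H$ be an ample divisor on $S$ defined over $F$. There is $c>0$ with the
following property. Suppose that $\eps>0$ is small, that $Z\subsetneq S$ is
closed, and that Vojta's inequality
\[
h_{K_S}\le\eps\,h_H+O(1)
\]
holds on $(S\setminus Z)(F)$. Then $Z$ contains at least
$\exp(c/\sqrt{\eps\log(1/\eps)})$ curves, each of degree at least
$\exp(c\sqrt{\eps^{-1}\log(1/\eps)})$.
\end{cor}

Lower bounds for the error term in the $abc$ conjecture go back to Stewart
and Tijdeman \cite{ST}. They concern the constant $O(1)$. In Corollary
\ref{arith} that constant is arbitrary, and what is large is the closed set
itself.

The surface $S$ is special. One might hope for better behavior on the very
general pairs of log general type studied in \cite{C}. This fails already
for lines in the plane.

\begin{thm}\label{lines}
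Let $D\subset\BP^2$ be any union of $d\ge5$ lines, no three concurrent.
Then $(d-3)\deg C-\chi(C,D)$ has exponentially many exceptions. In
particular there are infinitely many rational curves with
\[
\chi(C,D)<(d-3)\deg C-\frac{\deg C}{(\log\deg C)^2}.
\]
\end{thm}

Rational plane curves with given degree and given contact orders along $D$
form a family of expected dimension $\chi(C,D)+1-(d-3)\deg C$. For the
curves of Theorem \ref{lines} this number is negative and almost linear in
the degree. They exist for every arrangement all the same.

Theorem \ref{lines} is about the constant $A=1$. Its proof also gives
examples for an arbitrary fixed $A$, on a pair of log Kodaira dimension
zero.

\begin{thm}\label{conic}
Let $D\subset\BP^2$ be the union of the conic $uv=1$ and the line at
infinity. Let $p\notin D$ be any point other than $(0,0)$. For every
$A\ge0$, the function $\mult_pC-A\,\chi^+(C,D)$ has exponentially many
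exceptions.
\end{thm}

Here $\mult_pC$ is the left side of \eqref{lv} on the blowup of $\BP^2$ at
$p$.

\subsection{Basic strategy}

Consider curves $x\mapsto(t(x),x^N)$ in $\BP^1\times\BC^*$, and blow up the
three points $(0,1)$, $(\infty,1)$ and $(1,1)$. The log canonical degree of
such a curve is the sum of its three multiplicities, minus $2\deg t$.
Simple zeros and poles of $t$ at $N$-th roots of unity therefore cost
nothing, and every $N$-th root of unity at which $t=1$ is a gain.

The use of a power map to collect many roots of unity in one point is not
new. It underlies the interpretation of $\gcd(a^N-1,b^N-1)$ on a blowup
\cite{S}, and the examples of Cheng and van Dobben de Bruyn in positive
characteristic \cite{CD}.

Take $N=kw$. It is easy to gain about $w$, which is the fraction $1/k$ of
the degree, with a function $t$ of $x^w$. But this is only a multiple cover
of a curve of small degree. The problem is to destroy the symmetry without
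losing the gain. We do so with the factors
\begin{equation}\label{factor}
\frac{1-x^{N/l}}{1-x^{N/l-N/k}},\qquad l\mid N,\quad l\text{ close to }k.
\end{equation}
Such a factor is equal to $1$ at almost all $w$-th roots of unity. Its zeros
are $N$-th roots of unity, and it has at most $w|k-l|/l$ poles. We can thus
afford roughly $\sqrt k$ of these factors. If the $l$ are distinct primes,
the resulting map is birational onto its image. Its degree is about the
product of those primes, which is exponential in $\sqrt k$, while the gain
is still of order $1/k$ times the degree.

Section \ref{prelim} chooses the primes. Section \ref{gm} carries out this
plan and proves Theorems \ref{lines} and \ref{conic}. Section \ref{ell}
replaces $\BC^*$ by an elliptic curve with complex multiplication, and then
divides by an involution to obtain $S$.

\subsection{Some questions}

Our results are lower bounds. They do not contradict Conjecture \ref{LV},
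and we prove no matching upper bound.

\begin{question}
On a fixed surface, do rational curves satisfy
$K_X\cdot C\le \deg C/(\log\deg C)^{\theta}+O(1)$ for some $\theta>0$ and
all $\deg C\ge2$?
\end{question}

By Theorem \ref{main} one cannot take $\theta>2$ in general.

\begin{question}
Is there an analogue of Theorem \ref{main} on a blowup of a K3 surface, or
an analogue of Theorem \ref{lines} for a very general smooth plane curve?
\end{question}

Our construction needs a fibration by copies of one algebraic group, and it
gives no information in these two cases.

\subsection{Conventions}

\begin{enumerate}
\item We work over $\BC$ unless a number field is named. Curves are reduced
and irreducible. A curve is rational if its normalization is $\BP^1$.
\item For $R=\BZ$ or $\BZ[i]$ and $0\ne a\in R$, we put $\nm a=\#(R/aR)$.
\item The group of $m$-th roots of unity is $\mu_m$.
\end{enumerate}

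\section{Preliminaries}\label{prelim}

Let $R=\BZ$ or $\BZ[i]$, and fix $0<\eta\le1/8$. For a large real number
$Q$ put
\begin{equation}\label{j}
j=\Big\lfloor\frac1{10}\sqrt{\frac{\eta Q}{\log Q}}\Big\rfloor,
\qquad\text{so that}\quad 100j^2\log Q\le\eta Q .
\end{equation}

\begin{lem}\label{cluster}
For all large $Q$ there are $k\in R$ and a set $\Lambda\subset R$ of $j$
further elements with the following properties. The norms of these $j+1$
elements are distinct rational primes in $(Q,2Q]$, and
\begin{equation}\label{close}
\sum_{l\in\Lambda}\nm{k-l}\le\eta Q.
\end{equation}
If $R=\BZ$, we may assume that $0<l<k$ for all $l\in\Lambda$.
\end{lem}

\begin{proof}
By the prime number theorem for the progression $1\bmod4$, the interval
$(Q,2Q]$ contains at least $Q/(3\log Q)$ primes congruent to $1$ modulo
$4$. Put $M=Q/(6j\log Q)$, which is at least $1$. If these primes are
divided into at most $M$ classes, one class has at least $2j\ge j+1$
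members.

For $R=\BZ$, cut $(Q,2Q]$ into $\lfloor M\rfloor$ equal intervals. Each has
length at most $2Q/M=12j\log Q$.

For $R=\BZ[i]$, write each prime as $\nm{a+bi}$ with $a,b>0$. Cut the square
$[0,\sqrt{2Q}]^2$ into $\lfloor\sqrt M\rfloor^2$ equal squares. Each has
squared diameter at most $16Q/M=96j\log Q$.

In both cases we find $j+1$ elements whose differences have norm at most
$100j\log Q$. Let $k$ be the one of largest norm. Then \eqref{close}
follows from \eqref{j}.
\end{proof}

For each large $Q$ we fix such a pair $(k,\Lambda)$. A subset
$L\subset\Lambda$ is called {\it large\/} if $\#L\ge j/2$.

\begin{lem}\label{count}
Let $\delta$ be as in Definition \ref{def}. Suppose that there is $c_1>0$
with the following property. For all large $Q$ there are pairwise distinct
rational curves $C_L$, indexed by the large subsets of $\Lambda$, such that
\[
\delta(C_L)>\frac{c_1}{Q}\deg C_L,\qquad
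\deg C_L\ge c_1\prod_{l\in L}\nm l .
\]
Then $\delta$ has exponentially many exceptions.
\end{lem}

\begin{proof}
Take $Q=c_1/\eps$. There are at least $2^{j-1}$ large subsets, and
$\deg C_L\ge c_1Q^{j/2}$ for each of them. By \eqref{j}, $j$ is at least a
constant times $(\eps\log(1/\eps))^{-1/2}$. Hence $j\log Q$ is at least a
constant times $(\eps^{-1}\log(1/\eps))^{1/2}$.
\end{proof}

\section{Proofs of Theorems \ref{lines} and \ref{conic}}\label{gm}

We treat the multiplicative group first, since all the main ideas appear
there in a simpler form.

\subsection{Construction of the curves}

Take $R=\BZ$, and let $L\subset\Lambda$ be large. Put
\[
w=\prod_{l\in L}l,\qquad N=kw,\qquad b_l=\frac Nl,\qquad
a_l=b_l-w=\frac{w(k-l)}l .
\]
The $a_l$ are distinct integers with $0<a_l<b_l$. By \eqref{close},
\begin{equation}\label{suma}
\sum_{l\in L}a_l\le\eta w .
\end{equation}
Given $\tau,\gamma\in\BC^*$, choose $\kappa$ with $\kappa^k=\gamma$, and
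define two rational functions of $x$ by
\begin{equation}\label{t}
t=\tau\prod_{l\in L}\frac{1-x^{b_l}}{1-\kappa x^{a_l}},\qquad y=x^N.
\end{equation}

\begin{prop}\label{mult}
For large $Q$ these functions have the following properties.
\begin{enumerate}
\item $\deg t\le N$.
\item Every zero of $t$ in $\BC^*$ satisfies $y=1$. In $\BC^*$ the function
$t$ has at most $\eta w$ poles and at most $\eta w$ multiple zeros.
\item At least $w/2$ points of $\BC^*$ satisfy $(t,y)=(\tau,\gamma)$.
\item $\BC(t,y)=\BC(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We have $\deg t\le\sum b_l\le jN/Q\le N$.

(2) The zeros lie in $\bigcup_l\mu_{b_l}\subset\mu_N$. The number of poles
is bounded by \eqref{suma}. A multiple zero lies in
$\mu_{b_l}\cap\mu_{b_{l'}}$ for some $l\ne l'$. This group has order
$N/(ll')\le2w/Q$. So there are at most $j^2w/Q\le\eta w$ multiple zeros.

(3) Consider the $w$ roots of $x^w=\kappa$. Each satisfies $y=\gamma$, and
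$x^{b_l}=\kappa x^{a_l}$ for all $l$. Hence $t=\tau$ at such a root, unless
$x^{b_l}=1$ for some $l$. For a given $l$ this happens for at most
$\gcd(w,b_l)=w/l$ roots. At least $w(1-j/Q)\ge w/2$ roots remain.

(4) The extension $\BC(x)/\BC(y)$ is Galois with group $\mu_N$. It suffices
to show that $t(\sigma x)\ne t(x)$ whenever $\sigma\in\mu_N$ has prime
order.

Suppose that the order is $l\in L$. Since $l$ divides $a_{l'}$ and $b_{l'}$
for $l'\neq l$, all factors of $t$ except the $l$-th are invariant. Since
$l\mid w$ and $l\nmid b_l$, we have $s:=\sigma^{b_l}=\sigma^{a_l}\ne1$.
Invariance of the $l$-th factor would mean
\[
(1-sx^{b_l})(1-\kappa x^{a_l})=(1-x^{b_l})(1-s\kappa x^{a_l}).
\]
Comparing the coefficients of $x^{a_l}$ gives $s=1$, a contradiction.

Suppose that the order is $k$. The numerator in \eqref{t} is invariant,
because $k\mid b_l$. The lowest nonconstant term of the denominator is
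$-\kappa x^{a}$, where $a=\min a_l$. As $a\equiv-w\not\equiv0\pmod k$, the
denominator is not invariant.
\end{proof}

\subsection{Proof of Theorem \ref{lines}}

Let $D_1,\dots,D_d$ be the lines, and take $\eta=1/8$. Choose affine
coordinates $(t,y)$ such that $D_1=\{t=0\}$, $D_2=\{y=0\}$, the line $D_3$
is at infinity, and $D_1\cap D_4=(0,1)$. No three lines are concurrent, so
$p=D_4\cap D_5$ is a point $(\tau,\gamma)$ of $(\BC^*)^2$.

Let $\nu:\BP^1\to\BP^2$ be given by \eqref{t}, and let $C_L$ be its image.
By Proposition \ref{mult}(4), $\nu$ is the normalization of $C_L$. The
degree $e$ of $C_L$ satisfies
\[
N=\deg y\le e\le\deg t+\deg y\le2N.
\]
The coordinate $y$ has degree $N$ on $C_L$, and $N$ determines $L$. So the
curves $C_L$ are distinct.

We now count $\nu^{-1}(D)$. Each line has at most $e$ preimages, and the
preimages of $p$ are shared by $D_4$ and $D_5$. Therefore
\[
\#\nu^{-1}(D_4\cup\dots\cup D_d)\le(d-3)e-w/2 .
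\]
The set $\nu^{-1}(D_1\cup D_2\cup D_3)$ consists of $0$, $\infty$, and the
zeros and poles of $t$ in $\BC^*$. The zeros map to $(0,1)\in D_4$, so they
have already been counted. There are at most $w/8$ poles. Hence
\[
\chi(C_L,D)\le(d-3)e-\frac{3w}8 .
\]
Since $w=N/k\ge e/(4Q)$, we get $(d-3)e-\chi(C_L,D)>e/(16Q)$. Lemma
\ref{count} completes the proof. \qed

\subsection{Proof of Theorem \ref{conic}}

Take $\eta=1/(8A+8)$. Write $p=(u_0,v_0)$. By symmetry we may assume that
$u_0\ne0$. Apply Proposition \ref{mult} with $\tau=u_0$ and
$\gamma=1-u_0v_0$, and define $\nu:\BP^1\to\BP^2$ by
\[
u=t,\qquad v=\frac{1-y}{t}.
\]
Since $y=1-uv$, the map $\nu$ is the normalization of its image $C_L$. As
before, the curves $C_L$ are distinct. The degree $e$ of $C_L$ satisfies
$N=\deg(uv)\le2e$ and $e\le\deg u+\deg v\le3N$.

Let $x\in\BC^*$ be neither a pole nor a multiple zero of $t$. Then $u$ and
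$v$ are regular at $x$, because $1-y$ vanishes at every zero of $t$.
Moreover $uv=1-x^N\ne1$. So $\nu(x)\notin D$, and it follows that
$\chi^+(C_L,D)\le2\eta w$.

On the other hand $\mult_pC_L\ge\#\nu^{-1}(p)\ge w/2$. Thus
\[
\mult_pC_L-A\,\chi^+(C_L,D)>\frac w4\ge\frac e{24Q},
\]
and Lemma \ref{count} applies. \qed

\section{Proof of Theorem \ref{main}}\label{ell}

\subsection{Construction of the surface}

Let $E$ be the elliptic curve $\zeta^2=\xi^3-\xi$. The ring $\BZ[i]$ acts
on it by $i(\xi,\zeta)=(-\xi,i\zeta)$. A nonzero $a\in\BZ[i]$ acts as an
\'etale map of degree $\nm a$, with kernel $E[a]\cong\BZ[i]/(a)$.

Let $T=E[3]\setminus\{0\}$, a set of eight points, and let
$F=\BQ(i,E[3])$. Choose two distinct values $\xi_1,\xi_2$ taken by $\xi$ on
$T$, and put
\[
f=\frac{\xi-\xi_1}{\xi-\xi_2},\qquad g=\frac\zeta\xi .
\]
Both functions have two simple zeros and two simple poles. The function $f$
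is even, with its zeros and poles in $T$. The function $g$ is odd, with its
zeros and poles in $E[2]$.

We write $(t,y)$ for a point of $\BP^1\times E$. Let $X$ be the blowup of
$\BP^1\times E$ at the finite set
\[
P=\big(\{0,\infty\}\times T\big)\cup\big(g(T)\times\{0\}\big).
\]
The involution $\iota(t,y)=(-t,-y)$ preserves $P$. Its fixed locus
$\{0,\infty\}\times E[2]$ is disjoint from $P$. So $\iota$ acts on $X$ with
eight isolated fixed points, and $X/\iota$ has eight ordinary double
points. We define $S$ to be the minimal resolution of $X/\iota$.

The surface $S$ is defined over $F$. It is rational, since its function
field is $F(\xi,t\zeta)$. The map $X\to X/\iota$ is \'etale in codimension
one, and $S\to X/\iota$ is crepant. Hence both $K_X$ and $K_S$ are
pullbacks of $K_{X/\iota}$.

\subsection{Construction of the curves}

Take $R=\BZ[i]$ and $\eta=1/20$ in Section \ref{prelim}. For a large subset
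$L\subset\Lambda$ put
\[
v=\prod_{l\in L}l,\qquad N=3kv,\qquad b_l=\frac Nl,\qquad
a_l=b_l-3v=\frac{3v(k-l)}l .
\]
By \eqref{close},
\begin{equation}\label{sumaE}
\sum_{l\in L}\nm{a_l}\le9\eta\nm v,\qquad 0<\nm{a_l}<\nm{b_l}.
\end{equation}
Define $\phi=(t,y):E\to\BP^1\times E$ by
\begin{equation}\label{tE}
t(x)=g(vx)\prod_{l\in L}\frac{f(b_lx)}{f(a_lx)},\qquad y(x)=Nx .
\end{equation}
This map is defined over $F$ and satisfies $\phi(-x)=\iota\phi(x)$. Each of
the at most $2j+1$ functions appearing in $t$ has degree at most
$2\nm N/Q$. So for large $Q$,
\begin{equation}\label{degE}
\deg t\le\deg y=\nm N=9\nm k\,\nm v\le18Q\nm v .
\end{equation}

\begin{prop}\label{bir}
For large $Q$ the map $\phi$ is birational onto its image.
\end{prop}

\begin{proof}
For a point $s\in E$ of order greater than $2$, put
\[
f_s(x)=\frac{f(x+s)}{f(x)},\qquad g_s(x)=\frac{g(x+s)}{g(x)}.
\]
A set of two points cannot be invariant under translation by $s$. So $f_s$
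and $g_s$ are nonconstant, and their degrees lie between $2$ and $4$.

The map $y$ is Galois with group $E[N]$. It suffices to show that $t$ is not
invariant under any $\sigma\in E[N]$ of prime order. We have
\[
E[N]=E[3]\oplus E[k]\oplus\bigoplus_{l\in L}E[l].
\]
The orders of these summands are pairwise coprime, so $\sigma$ lies in one
of them. Assume that $t(x+\sigma)=t(x)$.

If $\sigma\in E[3]$, then all $a_l$ and $b_l$ kill $\sigma$, while
$s=v\sigma$ has order $3$. We get $g_s=1$, which is impossible.

If $\sigma\in E[l]$, then $v$ kills $\sigma$, and so do $a_{l'}$ and
$b_{l'}$ for $l'\ne l$. The point $s=b_l\sigma=a_l\sigma$ has order
$\nm l$. We get $f_s(b_lx)=f_s(a_lx)$. The two sides have different degrees
by \eqref{sumaE}.

If $\sigma\in E[k]$, then all $b_l$ kill $\sigma$. The point $s=v\sigma$ has
order $\nm k$, and so has $a_l\sigma=-3s$. We get
\[
g_s(vx)=\prod_{l\in L}f_{-3s}(a_lx).
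\]
The left side has degree at least $2\nm v$. The right side has degree at
most $4\sum\nm{a_l}\le36\eta\nm v<2\nm v$. This is again a contradiction.
\end{proof}

\subsection{The canonical degree}

Let $\Gamma_L\subset X$ be the proper transform of $\phi(E)$.

\begin{prop}\label{can}
For large $Q$ we have $K_X\cdot\Gamma_L\ge2\nm v$.
\end{prop}

\begin{proof}
The canonical class of $\BP^1\times E$ is the pullback of $K_{\BP^1}$. By
Proposition \ref{bir},
\begin{equation}\label{KX}
K_X\cdot\Gamma_L=-2\deg t+\sum_{p\in P}\mult_p\phi(E)
\ge-2\deg t+\#\phi^{-1}(P).
\end{equation}
We count the preimages of the two parts of $P$ separately.

There are $8\nm v$ points $x$ with $vx\in T$. For such a point $3vx=0$, so
$y(x)=0$ and $b_lx=a_lx$. The point $b_lx$ is killed by $l$, so it does not
lie in $T$. Hence $f(b_lx)=f(a_lx)$ is finite and nonzero, and
$t(x)=g(vx)\in g(T)$. Thus
\begin{equation}\label{gain}
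\#\phi^{-1}\big(g(T)\times\{0\}\big)\ge8\nm v .
\end{equation}

Next, for $x\in E$ let $n(x)$ be the number of $l\in L$ such that $b_lx$ is
a zero or a pole of $f$. Let $r(x)$ be the sum of the absolute values of
the orders at $x$ of the remaining functions in \eqref{tE}, namely $g(vx)$
and the $f(a_lx)$. Then $|\ord_xt|\le n(x)+r(x)$. By \eqref{sumaE},
\begin{equation}\label{sumr}
\sum_x r(x)=4\nm v+4\sum_l\nm{a_l}\le(4+36\eta)\nm v .
\end{equation}
For $l\ne l'$, the homomorphism $x\mapsto(b_lx,b_{l'}x)$ has kernel
$E[N/(ll')]$, whose order is at most $18\nm v/Q$. There are $16$ ordered
pairs of zeros or poles of $f$. Using \eqref{j}, we obtain
\begin{equation}\label{sumn}
\sum_x\binom{n(x)}2\le\frac{j^2}2\cdot16\cdot\frac{18\nm v}Q\le2\eta\nm v .
\end{equation}

Let $W$ be the set of $x$ with $n(x)\ge1$ and $\ord_xt\ne0$. If $x\in W$,
then $b_lx\in T$ for some $l$. Since $l$ is prime to $3$, also
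$y(x)=l\,b_lx\in T$. So $\phi(W)\subset\{0,\infty\}\times T$. We claim that
for every $x$,
\begin{equation}\label{local}
|\ord_xt|-\mathbf 1_W(x)\le r(x)+\binom{n(x)}2 .
\end{equation}
For $x\in W$ this follows from $n-1\le\binom n2$. For $x\notin W$, either
$n(x)=0$ or $\ord_xt=0$, and the claim is clear.

Sum \eqref{local} over $x$ and apply \eqref{sumr} and \eqref{sumn}. This
gives
\begin{equation}\label{loss}
2\deg t-\#\phi^{-1}\big(\{0,\infty\}\times T\big)\le(4+38\eta)\nm v .
\end{equation}
By \eqref{KX}, \eqref{gain} and \eqref{loss},
$K_X\cdot\Gamma_L\ge(4-38\eta)\nm v\ge2\nm v$.
\end{proof}

\subsection{Passing to the quotient}

Since $\phi(-x)=\iota\phi(x)$, the map $E\to\Gamma_L$ descends to a map from
$E/\{\pm1\}=\BP^1_F$ to $X/\iota$. It lifts to a morphism
$\psi:\BP^1_F\to S$. Let $C_L$ be its image. By Proposition \ref{bir},
$\psi$ is birational onto $C_L$, and $\Gamma_L$ has degree two over its
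image in $X/\iota$. Proposition \ref{can} and \eqref{degE} now give
\begin{equation}\label{KS}
K_S\cdot C_L=\tfrac12K_X\cdot\Gamma_L\ge\nm v\ge\frac{\nm N}{18Q}.
\end{equation}

It remains to compare $\nm N$ with $\deg C_L$. The invariant functions
$t^2$ and $\xi(y)$ define a generically finite morphism
$S\to\BP^1\times\BP^1$. Let $B$ be the pullback of $\mathcal O(1,1)$. On
$C_L$ the two functions have degrees $\deg t$ and $\nm N$. The number
$\nm N$ determines $L$, so the curves $C_L$ are distinct. By \eqref{degE},
\[
\nm N\le B\cdot C_L\le2\nm N .
\]

Let $H$ be any ample divisor on $S$. Since $B$ is big, there is $m\ge1$ such
that $mH-B$ is ample and $mB-H$ is linearly equivalent to an effective
divisor. For large $Q$ no $C_L$ is a component of that fixed divisor,
because $B\cdot C_L\ge Q$. Hence
\[
\frac{\nm N}{m}\le\deg C_L\le2m\nm N .
\]
Together with \eqref{KS}, this gives $K_S\cdot C_L\ge\deg C_L/(36mQ)$.
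Lemma \ref{count} applies with $c_1=1/(37m)$, and Theorem \ref{main}
follows. \qed

\subsection{Proof of Corollary \ref{arith}}

Let $C$ be one of the curves just constructed, with
$K_S\cdot C>\eps\deg C$, and let $\psi:\BP^1_F\to C$ be its
parametrization. By the functoriality of heights,
\[
h_{K_S}(\psi(x))-\eps\,h_H(\psi(x))=(K_S\cdot C-\eps\deg C)\,h(x)+O(1)
\]
for $x\in\BP^1(F)$. The right side is unbounded above on the complement of
any finite subset of $\BP^1(F)$. So $Z$ contains infinitely many points of
$C$, and therefore contains $C$. The corollary now follows from Theorem
\ref{main} and Definition \ref{def}. \qed

\end{document}
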